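# A structure theorem for Gorenstein covers of degree 6

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe, over any complex base scheme $Y$, all Gorenstein covers of degree $6$ having no $G$-fat point as a fibre. These include all covers of degree $6$ between smooth varieties. They are equivalent to an open class of principal $E_8$-bundles on $Y\times\mathbb P^1$ which are equivariant for the icosahedral group. The Casnati–Ekedahl bundles of the cover appear at the three special orbits in $\mathbb P^1$, and the matrix of linear syzygies of its nine quadrics is the equation of a theta divisor.

## 1. Introduction and notation

A cover of degree $d$ is a finite locally free morphism $\varrho\colon X\to Y$ of rank $d$. When its fibres are Gorenstein, Casnati and Ekedahl embed $X$ in a $\mathbb P^{d-2}$-bundle $\mathbb P(\mathcal E)$, with arithmetically Gorenstein fibres [C–E]. For $d=3,4,5$ this leads to structure theorems: the cover is given by a binary cubic, a pair of conics, or a skew $5\times5$ matrix of linear forms (see [Mi], [C–E], [Cs1]). The same data parametrize fields and rings of small degree (see [W–Y], [Bh]). They come from gradings of $G_2$, $F_4$ and $E_8$.

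For $d=6$ the fibres have codimension $4$ and, to our knowledge, only particular constructions of covers were available (see e.g. [Cs2]). Casnati and Notari compared several of them in [C–N]. They also proved that there are $20$ Gorenstein algebras of degree $6$, and that the corresponding Hilbert scheme is irreducible and is singular exactly at the *$G$-fat point*
$$G_6=\operatorname{spec}\mathbb C[x_1,\dots,x_4]/(x_ix_j,\ x_i^2-x_j^2)_{i\ne j}.$$
Thus a description by unobstructed data can hold at most away from $G_6$. We call a cover of degree $6$ *lean* if its geometric fibres are Gorenstein and different from $G_6$. If $X$ and $Y$ are smooth, the fibres are locally complete intersections, so the cover is lean. In this paper we describe all lean covers.

Our starting point is Borovik's discovery [Bo] of a subgroup $\Gamma\cong\mathfrak A_5$ of $E_8$ whose centralizer is $\mathfrak S_6$. We let $\Gamma$ act on $\mathbb P^1$ as the icosahedral group. There are three non-free orbits, represented by points $p_m$ with stabilizers $\Gamma_m$ of order $m=2,3,5$.

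An *icosahedral bundle* over $Y$ is a $\Gamma$-equivariant principal $E_8$-bundle $\mathcal P$ on $Y\times\mathbb P^1$ such that, at each $(y,p_m)$, the action of $\Gamma_m$ on the fibre is conjugate to the inclusion $\Gamma_m\subseteq E_8$.

**Theorem A.** *Every icosahedral bundle $\mathcal P$ over a complex scheme $Y$ determines a cover $X(\mathcal P)\to Y$ of degree $6$, functorially and compatibly with base change. This construction is an equivalence between the groupoid of those $\mathcal P$ for which $X(\mathcal P)$ is lean (an open condition) and the groupoid of all lean covers of $Y$.*

The centralizers $H_2,H_3,H_5\subseteq E_8$ of $\Gamma_2,\Gamma_3,\Gamma_5$ have types $D_8$, $A_8$, $A_4\times A_4$. Restricting $\mathcal P$ to $Y\times\{p_m\}$ we therefore obtain a $\mathbb P^{15}$-bundle $\mathbb P_2$ containing a quadric bundle $Q$, a $\mathbb P^8$-bundle $\mathbb P_3$, and two $\mathbb P^4$-bundles $\mathbb P_5,\mathbb P_5'$.

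On the other hand a lean cover carries, besides $\mathcal E$, the bundle $\mathcal N_1$ of its $9$ quadrics and the bundle $\mathcal N_2$ of their $16$ linear syzygies. We will see that the cubics which are double along it form a bundle $\mathcal S$ of rank $5$.

**Theorem B.** *Assume that $X(\mathcal P)$ is lean.*

*i) There are natural isomorphisms*
$$\mathbb P_2\cong\mathbb P(\mathcal N_2^\vee),\qquad \mathbb P_3\cong\mathbb P(\mathcal N_1),\qquad \mathbb P_5\cong\mathbb P(\mathcal E),\qquad \mathbb P_5'\cong\mathbb P(\mathcal S).$$

*ii) Each point of $Q\times_Y\mathbb P_3\times_Y\mathbb P_5$ defines a modification of $\mathcal P$ which descends to an ordinary $E_8$-bundle on the line $\mathbb P^1/\Gamma$. The pull-back of the divisor of non-trivial bundles is defined by the syzygy map $\alpha\colon\mathcal N_2\to\mathcal N_1\otimes\mathcal E$, viewed as a trilinear form.*

So $\mathcal P$ directly produces the $9\times16$ matrix of linear forms presenting the ideal of $X(\mathcal P)$. It takes the place of the skew $5\times5$ matrix of degree $5$.

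Besides [C–N] and [Bo], we use Lusztig's uniqueness theorem for $\Gamma$ [Lu]. The idea of studying syzygy bundles through representations of the symmetric group is found in [C–V–Z]. Spin groups and root systems of type $E$ occur in the local theory of codimension $4$ in [Rd] and [C–L–W], whose results we do not use.

Section 2 deals with the four bundles of a lean cover, and Section 3 with the most general icosahedral bundles. In Section 4 we match the two sides in codimension $1$ and construct $X(\mathcal P)$. Sections 5 and 6 complete the proofs of Theorems A and B. Section 7 collects consequences and questions.

**Notation.** We work over $\mathbb C$ and set $\mathbb P(\mathcal V)=\operatorname{proj}\operatorname{Sym}\mathcal V$. The Lie algebra of $E_8$ is $\mathfrak e$. We identify characters and cocharacters by the form for which roots have square $2$; then $\operatorname{tr}(\operatorname{ad}\lambda\operatorname{ad}\mu)=60(\lambda,\mu)$. We denote by $\widetilde\Gamma\subseteq \mathrm{SL}_2$ the inverse image of $\Gamma\subseteq\mathrm{PGL}_2$. It is a perfect group.

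We often use Hartogs' principle on a regular scheme: isomorphisms of vector bundles, principal bundles or covers extend uniquely across codimension $2$. Since $\mathrm{GL}(\mathfrak e)/E_8$ is affine, an $E_8$-bundle extends across codimension $2$ if and only if the reflexive extension of its adjoint bundle is locally free.

## 2. Four bundles attached to a lean cover

Let $\mathscr C$ be the stack of covers of degree $6$ and $\mathscr C^{lean}$ the open substack of lean covers. Put $A_*=\mathbb C[x]/(x^2)\times\mathbb C^4$.

**Proposition 2.1.** *The stack $\mathscr C^{lean}$ is smooth and irreducible of dimension $0$, and has finitely many points. Its open point is $\mathbb C^6$, its only point of codimension $1$ is $A_*$, and its points of codimension $2$ are curvilinear.*

*Proof.* The forgetful map from the Hilbert scheme to $\mathscr C$ is smooth, so the first assertion follows from [C–N, Corollary 2.3, Remark 4.6, Proposition 5.1, Theorem 5.4]. The codimension of a point is then the dimension of its automorphism group.

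The local algebras listed in [C–N] are all weighted homogeneous. Take one of length at least $3$ and embedding dimension $e$. The Euler derivation and the derivations with values in the socle give $\dim\operatorname{Aut}\ge e+1$. The remaining assertions follow. $\square$

We denote by $\mathscr C^s$ the open substack with points $\mathbb C^6$ and $A_*$.

For a Gorenstein cover let $\mathcal E=(\varrho_*\mathcal O_X/\mathcal O_Y)^\vee$ and let $\mathfrak I$ be the ideal sheaf of $X\subseteq\mathbb P(\mathcal E)$. Let $\mathcal N_1\subseteq\operatorname{Sym}^2\mathcal E$ and $\mathcal I_3\subseteq\operatorname{Sym}^3\mathcal E$ be the forms vanishing on $X$, and put $\mathcal N_2=\ker(\mathcal N_1\otimes\mathcal E\to\mathcal I_3)$. By the resolution of the fibres [C–N, (2.3.1)], these are kernels of surjections of vector bundles. They have ranks $9,29,16$ and commute with base change.

**Lemma 2.2.** *On $\mathscr C^{lean}$ the map $\mathcal I_3\to\varrho_*(\mathfrak I/\mathfrak I^2(3))$ is a surjection of vector bundles. Its kernel $\mathcal S$ has rank $5$.*

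*Proof.* For a fibre $X\subseteq\mathbb P^4$, Gorenstein duality shows that the length of $\mathfrak I/\mathfrak I^2$ is the dimension of the tangent space to the Hilbert scheme. This is $24$ when $X$ is lean. Since $\mathscr C^{lean}$ is reduced, the target is locally free of rank $24$.

Let $I\subseteq S=\mathbb C[x_0,\dots,x_4]$ be the ideal of $X$, with $x_0$ nowhere zero on $X$. Modulo $x_0$ it becomes the ideal of $G_6$, whose square contains all quartics [C–N, Proposition 3.3 and proof of Theorem 3.5]. Thus $x_0\colon(S/I^2)_t\to(S/I^2)_{t+1}$ is onto for $t\ge3$. Hence $S_3$ maps onto $H^0(\mathcal O/\mathfrak I^2(3))$, and so $I_3$ maps onto $H^0(\mathfrak I/\mathfrak I^2(3))$. $\square$

The *model family* is the cover of $\operatorname{spec}\mathbb C[u]$ formed by $\{x^2=u\}$ and four further sheets. It is versal for $A_*$. After setting $u=v^2$ it is trivial for $v\ne0$, and its monodromy is a transposition $\tau$.

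Let $\mathcal V$ be a vector bundle on $\mathscr C^s$. Its fibre $V$ at $\mathbb C^6$ is a representation of $\mathfrak S_6$, and on the $v$-line $\mathcal V$ becomes a lattice in $V[v^{\pm1}]$. Give $x$ and $v$ degree $-1$. Then $\mathcal V$ is a graded free $\mathbb C[u]$-module, and a generator of degree $j$ has the form
$$v^{-j}e,\qquad e\in V,\quad \tau e=(-1)^je.\tag{2.3}$$
We record the degrees of the generators by a Laurent polynomial in $q$.

**Lemma 2.4.** *The representations and the degrees are as follows.*

| $\mathcal V$ | $\mathcal N_2^\vee$ | $\mathcal N_1$ | $\mathcal E$ | $\mathcal S$ |
|---|---|---|---|---|
| $V$ | $V_{(3,2,1)}$ | $V_{(4,2)}$ | $V_{(5,1)}$ | $V_{(3,3)}$ |
| degrees | $8+8q^{-1}$ | $3q+6$ | $q+4$ | $2q+3$ |

*In each case the lattice is spanned, up to a power of $v$, by $v^{-1}V^{\uparrow}\oplus V^{\downarrow}$. Here $V^\uparrow$ and $V^\downarrow$ are the eigenspaces of $\tau$ corresponding to the higher and the lower degree.*

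*Proof.* The case of $\mathcal E$ is clear. Choose coordinates $y_0,\dots,y_4$ of degrees $1,0,0,0,0$. The scheme $\operatorname{spec}A_*$ consists of the last four coordinate points and of the tangent vector at $[1,0,0,0,0]$ pointing to $[0,1,1,1,1]$. Its quadrics are spanned by $y_iy_j$ and $y_0(y_i-y_j)$, $1\le i<j\le4$, which gives $3q+6$.

Its coordinate ring has basis $y_0^3,y_0^2y_1,y_1^3,\dots,y_4^3$ in degree three. Thus $\mathcal I_3$ has degrees $3q^2+10q+16$, and $\mathcal N_2$ has degrees
$$(q+4)(3q+6)-(3q^2+10q+16)=8q+8.$$

A cubic is double along this scheme exactly when it is $y_0a+b$, where $a,b$ are combinations of squarefree monomials in $y_1,\dots,y_4$, the quadric $a$ is singular at $(1,1,1,1)$, and $b$ vanishes there. This gives $2q+3$.

Finally,
$$V_{(5,1)}\otimes V_{(4,2)}=V_{(5,1)}\oplus V_{(4,2)}\oplus V_{(4,1,1)}\oplus V_{(3,3)}\oplus V_{(3,2,1)}.\tag{2.5}$$
Removing the permutation representation from $\operatorname{Sym}^2V_{(5,1)}$ leaves $V_{(4,2)}$. Removing it from $\operatorname{Sym}^3V_{(5,1)}$ leaves the first four summands of (2.5). This identifies $\mathcal N_1$ and $\mathcal N_2$. By (2.3), $\tau$ has trace $1$ on the fibre of $\mathcal S$, which is therefore $V_{(3,3)}$. The assertion about lattices is (2.3). $\square$

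## 3. Icosahedral bundles

We recall the following facts.

**Theorem 3.1.** *i) ([Bo]; see also [C–G], [L–S].) There is a subgroup $\Gamma\cong\mathfrak A_5$ of $E_8$ whose centralizer $W$ is isomorphic to $\mathfrak S_6$, and such that $[W,W]\cong\mathfrak A_6$ has finite centralizer.*

*ii) ([Lu, 0.1, 1.10, 4.5].) All homomorphisms $\mathfrak A_5\to E_8$ with finite centralizer are conjugate. For them, elements of order $2,3,5$ have centralizers of types $D_8$, $A_8$, $A_4\times A_4$.*

Let $\kappa_m$ be the character of $\Gamma_m$ on the cotangent line at $p_m$. The $\kappa_m$-eigenspace in $\mathfrak e$ is a half-spin module for $m=2$. For $m=3,5$ it has the form
$$\Lambda^3U_3,\qquad U_5\otimes\Lambda^2U_5'.$$
This defines representations $U_3,U_5,U_5'$, of dimensions $9,5,5$, of the universal covers of $H_3$ and $H_5$. Let $U_2$ be the vector representation of $\mathrm{Spin}_{16}$. A root occurring in the $\kappa_m$-eigenspace, viewed as a cocharacter, has the following weights, with multiplicities written as exponents:
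$$U_2:\ (\tfrac12)^8,(-\tfrac12)^8;\qquad U_3:\ (\tfrac23)^3,(-\tfrac13)^6;\qquad U_5:\ (\tfrac45)^1,(-\tfrac15)^4;\qquad U_5':\ (\tfrac35)^2,(-\tfrac25)^3.\tag{3.2}$$

For an icosahedral bundle $\mathcal P$, the frames over $Y\times\{p_m\}$ in which $\Gamma_m$ acts by its given inclusion form an $H_m$-bundle $\mathcal P_m$. The bundles $\mathbb P_2,\mathbb P_3,\mathbb P_5,\mathbb P_5'$ are those associated with $\mathbb P(U_2),\mathbb P(U_3),\mathbb P(U_5),\mathbb P(U_5')$.

Icosahedral bundles form an algebraic stack $\mathscr B$, locally of finite type. It is open and closed in the stack of all equivariant bundles (see [B–S], [He]). It is smooth, because the obstructions lie in $H^2(\mathbb P^1,\operatorname{ad}\mathcal P)^\Gamma=0$.

By Grothendieck's theorem, an $E_8$-bundle on $\mathbb P^1$ is induced from $\mathcal O(1)$ by a cocharacter $\mu$, so it is $\mathrm{SL}_2$-equivariant. Its automorphism group is the semidirect product of the centralizer $Z(\mu)$ and a unipotent group. A finite group has trivial $H^1$ with unipotent coefficients. Hence every $\Gamma$-equivariant structure is obtained by twisting with a homomorphism $\psi\colon\widetilde\Gamma\to Z(\mu)$ such that $\psi(-1)=\mu(-1)$. We write $\mathcal P(\mu,\psi)$ for the result. Then
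$$\operatorname{ad}\mathcal P(\mu,\psi)=\bigoplus_j\mathfrak e_j\otimes\mathcal O(j),$$
where the $\mathfrak e_j$ are the weight spaces of $\mu$, and $\mu(\mathbb G_m)$ acts by automorphisms. For each $\mu$ there are finitely many classes of $\psi$. Thus each quasi-compact open substack of $\mathscr B$ has finitely many points.

**Lemma 3.3.** *Let $\mathcal P(\mu,\psi)$ be icosahedral, and let $\chi_j$ be the $\Gamma$-invariant Euler characteristic of $\mathfrak e_j\otimes\mathcal O(j)$. Then $\sum\chi_j=0$ and $\sum j\chi_j=(\mu,\mu)$.*

*Proof.* The holomorphic Lefschetz formula gives
$$\chi_j=\frac{(j+1)\dim\mathfrak e_j}{60}+\sum_m\frac1m\sum_{1\ne\gamma\in\Gamma_m}\frac{\operatorname{tr}\big(\gamma\mid \mathfrak e_j\otimes\mathcal O(j)_{p_m}\big)}{1-\kappa_m(\gamma)}.$$
So $\sum\chi_j$ depends only on the actions at the $p_m$. For the trivial bundle with the given action of $\Gamma$ it equals $\dim\mathfrak e^\Gamma=0$.

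In $\sum j\chi_j$ the first terms add up to $(\mu,\mu)$. On the fibre at $p_m$ the cocharacter $\mu$ lies in the semisimple group $H_m$, so it has trace zero on each eigenspace of $\Gamma_m$. Thus the remaining terms add up to zero. $\square$

In particular $\dim\mathscr B=0$, and the codimension of a point is the dimension of its automorphism group.

**Definition 3.4.** An involution $\tau\in W$ is *special* if its centralizer in $E_8$ is $\mathrm{SL}_2\cdot E_7$, and the first factor can be identified with $\mathrm{SL}_2$ so that the projection $\Gamma\to\mathrm{PGL}_2$ is the given action on $\mathbb P^1$.

The identification is then unique, since $\Gamma$ has trivial centralizer in $\mathrm{PGL}_2$. For the same reason the centralizer of $\tau$ in $W$ is $W\cap E_7$. The inclusion of $\Gamma$ is induced by $g\mapsto g\cdot\psi(g)$ for a homomorphism $\psi\colon\widetilde\Gamma\to E_7$.

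Consider the $\mathrm{SL}_2$-equivariant extensions
$$0\longrightarrow\mathcal O(-1)\longrightarrow\mathcal W_u\longrightarrow\mathcal O(1)\longrightarrow0\tag{3.5}$$
whose class is $u$ times that of the Euler sequence. Together with $\psi$ they induce a family of icosahedral bundles, trivial for $u\neq0$. We denote its member at $u=0$ by $\mathcal P_\tau$.

**Proposition 3.6.** *The stack $\mathscr B$ is irreducible. Its open point is the trivial bundle, with automorphism group $W$. Points of codimension $1$ exist, and each of them is $\mathcal P_\tau$ for a special involution $\tau$.*

*Proof.* An open point has finite automorphism group, so $\mu=0$. Conversely, if $\mu=0$ then $H^1(\operatorname{ad}\mathcal P)=0$, so $\psi$ has finite centralizer by Lemma 3.3. By Theorem 3.1 there is exactly one such point, and its automorphism group is $W$.

Let $p$ denote the projection along $\mathbb P^1$. The non-trivial bundles form the support of the Cartier divisor $\Theta$ defined by the determinant of $Rp_*(\operatorname{ad}\mathcal P(-1))$. To see that $\Theta\neq\emptyset$, reglue the trivial bundle along a free orbit $O$, using the points of a projective line $\Lambda$ in the affine Grassmannian of $E_8$. If all these bundles were trivial, the family would be constant, as $\Lambda$ is simply connected. Away from $O$ the trivialization would be a morphism $\Lambda\times(\mathbb P^1\setminus O)\to E_8$, necessarily constant along $\Lambda$. Then all points of $\Lambda$ would coincide in the Grassmannian, a contradiction.

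Now let $\mathcal P(\mu,\psi)$ have codimension $1$. Then $H^0(\operatorname{ad}\mathcal P)^\Gamma$ is spanned by $\mu$, and $H^1(\operatorname{ad}\mathcal P)^\Gamma$ is a line of some weight $-k$. Lemma 3.3 gives $k=(\mu,\mu)$. On the other hand $k=(\beta,\mu)$ for a root $\beta$, so $k^2\le2(\mu,\mu)$. Hence $\mu$ is a root.

Thus $Z(\mu)=\mu(\mathbb G_m)\cdot E_7$, and $\psi$ takes values in $E_7$ because $\widetilde\Gamma$ is perfect. Using the subgroup $\mathrm{SL}_2$ attached to $\mu$, the family (3.5) deforms $\mathcal P(\mu,\psi)$ to the trivial bundle with the action $g\mapsto g\cdot\psi(g)$. After a conjugation this action is the given one. So $\tau=\mu(-1)$ is special and $\mathcal P(\mu,\psi)=\mathcal P_\tau$. $\square$

Let $\tau$ be special. Let $\mu_m$ be the cocharacter of its $\mathrm{SL}_2$ having weight $1$ on the line $\ell\subseteq\mathbb C^2$ which represents $p_m$, and weight $-1$ on the other line fixed by $\Gamma_m$. It lies in $H_m$, and $\mu_m(-1)=\tau$. Its root space $\operatorname{Hom}(\mathbb C^2/\ell,\ell)$ has character $\kappa_m$, so its weights are those in (3.2).

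**Lemma 3.7.** *We can identify $W$ with $\mathfrak S_6$ so that the special involutions are the transpositions. The projective representations $U_2,U_3,U_5,U_5'$ can then be identified with the four representations $V$ of Lemma 2.4, in that order, so that the higher weight space of $\mu_m$ is $V^\uparrow$.*

*Proof.* By Theorem 3.1, $\mathfrak A_6$ has no invariants in the Lie algebra of $H_m$. So $U_3,U_5,U_5'$ are irreducible. Their dimensions are odd and the Schur multiplier of $\mathfrak S_6$ has order $2$, so they lift to linear representations. Up to the sign character, $U_3$ is $V_{(4,2)}$, and each of $U_5,U_5'$ is $V_{(5,1)}$ or $V_{(3,3)}$.

Using the outer automorphism if necessary, we arrange that $U_5=V_{(5,1)}$. By (3.2) a special involution has eigenspaces of dimensions $1,4$ there, so it is a transposition. Special involutions exist and are stable under conjugation, hence all transpositions are special. The eigenspaces in $U_5'$ have dimensions $2,3$, so $U_5'=V_{(3,3)}$. In these three cases the higher weight space is $V^\uparrow$ by comparison of dimensions.

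On $U_2$ we have an orthogonal representation of $\mathfrak A_6$ or of its double cover, with no invariants in $\Lambda^2U_2$. It is thus a sum of distinct orthogonal irreducible representations. The faithful irreducible representations of the double cover $\mathrm{SL}_2(\mathbb F_9)$ are symplectic. So the summands are among those of $\mathfrak A_6$, of dimensions $1,5,5,8,8,9,10$.

By (3.2), $\tau$ acts through an orthogonal map of square $-1$. It would preserve any summand of odd dimension, which is impossible. Hence $U_2$ is the sum of the two representations of dimension $8$. These are exchanged by $\tau$, so $U_2$ is projectively $V_{(3,2,1)}$. The map equal to $1$ on one summand and $-1$ on the other commutes projectively with $W$ and exchanges the eigenspaces of $\tau$. Composing with it if necessary, we obtain the last assertion. $\square$

Therefore $\mathscr B$ has exactly one point of codimension $1$. We denote by $\mathscr B^s$ the open substack formed by it and the open point.

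## 4. The correspondence in codimension 1

**Proposition 4.1.** *There is an isomorphism $\sigma\colon\mathscr C^s\to\mathscr B^s$ for which Theorem B i) holds.*

*Proof.* Let $Y\to\mathscr C^s$ be smooth and let $\widetilde Y\to Y$ be the associated normal $W$-cover. Then $\widetilde Y$ is smooth, and its ramification divisor is the disjoint union of the fixed loci of the transpositions. Let $W\times\Gamma$ act diagonally on the trivial bundle $\widetilde Y\times\mathbb P^1\times E_8$.

Near the fixed locus $\{v=0\}$ of $\tau$, regard this bundle as induced from $\mathbb C^2\otimes\mathcal O$ through the $\mathrm{SL}_2$ of $\tau$. Replace $\mathbb C^2\otimes\mathcal O$ by the lattice
$$v^{-1}\mathcal O(-1)+v\,(\mathbb C^2\otimes\mathcal O).$$
The uniqueness in Definition 3.4 shows that the modified bundle is $W\times\Gamma$-equivariant. Since $\tau$ acts by $-1$ on both $v$ and $\mathbb C^2$, it acts trivially on the new fibres over $\{v=0\}$. Hence the bundle descends to $Y\times\mathbb P^1$. This defines $\sigma$, and $\sigma$ sends the model family to the family (3.5).

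Thus $\sigma$ is bijective on points and on first-order deformations. At the open point both automorphism groups are $W$. The group $\operatorname{Aut}\mathcal P_\tau$ has dimension $1$, so it is the centralizer of $\psi$ in $\mu(\mathbb G_m)\cdot E_7$, namely
$$\mu(\mathbb G_m)\cdot(W\cap E_7)=\mathbb G_m\times\mathfrak S_4.$$
The group $\operatorname{Aut}A_*=\mathbb G_m\times\mathfrak S_4$ maps isomorphically onto it, since rescaling $v$ acts through $\mu^{\pm1}$. So $\sigma$ is an isomorphism.

Along $p_m$ the modification is by $\mu_m(v)^{-1}$. By (3.2) and Lemma 3.7 it produces, up to a scalar, the lattices $v^{-1}V^\uparrow\oplus V^\downarrow$ of Lemma 2.4. Hence the four isomorphisms, which Lemma 3.7 provides over the open point, extend to $\mathscr C^s$. $\square$

**Proposition 4.2.** *The inverse of $\sigma$ extends to a morphism $\pi\colon\mathscr B\to\mathscr C$, and $\mathbb P(\pi^*\mathcal E)\cong\mathbb P_5$. The divisor $\Theta$ is $60$ times the discriminant divisor of the corresponding cover.*

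*Proof.* On $\mathscr B^s$ we have an algebra $\mathcal O\oplus\mathcal E^\vee$ with $\mathbb P(\mathcal E)\cong\mathbb P_5$. Take a smooth chart of $\mathscr B$ on which $\mathbb P_5$ is trivial. There $\mathcal E\cong\mathcal L^{\oplus5}$ outside codimension $2$, for some line bundle $\mathcal L$. Since $\mathcal L$ extends, so does $\mathcal E$. The multiplication and the isomorphism then extend by Hartogs' principle.

It suffices to compare the two divisors on the model family. There the discriminant is $u$, and the adjoint bundle is $\operatorname{Sym}^2\mathcal W_u\oplus\mathcal W_u^{\oplus56}\oplus\mathcal O^{\oplus133}$. The cohomology of $\mathcal W_u(-1)$ is computed by multiplication by $u$. That of $\operatorname{Sym}^2\mathcal W_u(-1)$ is computed by $u^2$ times an isomorphism $H^0(\mathcal O(1))\to H^1(\mathcal O(-3))$. So $\Theta$ has order $4+56=60$. $\square$

We define $X(\mathcal P)$ to be the cover classified by $\pi(\mathcal P)$.

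## 5. From simple covers to lean covers

We have to show that $\sigma$ extends to $\mathscr C^{lean}$. We need a standard Lefschetz-type statement.

**Lemma 5.1.** *Let $R$ be a regular local ring and $z$ a regular parameter. Let $\Xi\subseteq\operatorname{spec}R$ be closed, meeting $\{z=0\}$ in codimension at least $3$ inside $\{z=0\}$. If a vector bundle $\mathcal F$ on $U=\operatorname{spec}R\setminus\Xi$ is free on $U_0=U\cap\{z=0\}$, then it is free.*

*Proof.* Since $\Xi$ has codimension at least $3$, the module $H^1(U,\mathcal F)$ is finitely generated [SGA2, VIII.2.3]. Since $H^1(U_0,\mathcal O)=0$, multiplication by $z$ on this module is onto, so it vanishes. Hence a basis on $U_0$ lifts to sections on $U$. Their determinant is an element of $R$ with no zeros on $U_0$, so it is a unit. $\square$

**Proposition 5.2.** *The morphism $\sigma$ extends to $\mathscr C^{lean}$.*

*Proof.* Extensions are unique, so there is a largest open substack to which $\sigma$ extends. Suppose it is not everything. Choose a point $X_0$ outside it of least codimension $r\ge2$, and let $T=\operatorname{spec}\mathbb C[[t_1,\dots,t_r]]$ be its miniversal base. We have an icosahedral bundle $\mathcal P$ over $T\setminus\{0\}$. Let $\Xi\subseteq\{0\}\times\mathbb P^1$ be the locus where the reflexive extension of $\operatorname{ad}\mathcal P$ is not locally free. It suffices to prove that $\Xi=\emptyset$.

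*Step 1. If $r\ge3$, then $(0,p_5)\notin\Xi$.*

The bundles $\mathcal E$ and $\mathcal S$ are free on $T$; for $\mathcal S$ this is Lemma 2.2. The isomorphisms of Proposition 4.1 extend to $T\setminus\{0\}$, so $\mathbb P_5$ and $\mathbb P_5'$ are trivial there. The kernel of $H_5\to\mathrm{PGL}_5\times\mathrm{PGL}_5$ is finite, and $T\setminus\{0\}$ is simply connected. Hence $\mathcal P_5$ is trivial. Now apply Lemma 5.1 at $(0,p_5)$, with $z$ a coordinate on $\mathbb P^1$.

It follows that $\Xi$ is finite. This is also true if $r=2$, because a reflexive sheaf on a regular scheme is locally free in codimension $2$.

*Step 2. The bundle extends over a general plane in $T$.*

Take general coordinates, and let $\Sigma\supseteq L$ be the $(t_1,t_2)$-plane and the $t_1$-axis. Then $\Sigma\setminus\{0\}$ maps to $\mathscr C^s$, and the cover is étale over $L\setminus\{0\}$.

Let $\mathcal F$ be the reflexive extension of $\operatorname{ad}\mathcal P$ to $\Sigma\times\mathbb P^1$. Its restriction $\mathcal F_L$ to the regular surface $L\times\mathbb P^1$ is torsion-free. The double dual of $\mathcal F_L$ is the adjoint bundle of an icosahedral bundle $\mathcal P'$ over $L$. We obtain
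$$0\longrightarrow\mathcal F_L\longrightarrow\operatorname{ad}\mathcal P'\longrightarrow\mathcal Q\longrightarrow0,$$
with $\mathcal Q$ of finite length.

Let $A$ be the algebra of the given cover over $L$, and $A'$ that of $X(\mathcal P')$. They are orders in the same étale $\mathbb C((t_1))$-algebra. Write $\delta$ for the valuation of the discriminant.

By Proposition 4.2, the determinantal divisor of $Rp_*\mathcal F(-1)$ is $60$ times the discriminant on $\Sigma\setminus\{0\}$, hence on $\Sigma$. Its formation commutes with restriction to $L$ (see [K–M]), because $\mathcal F$ has no $t_2$-torsion. Thus $R^1p_*\mathcal F_L(-1)$ has length $60\,\delta(A)$. Likewise $R^1p_*(\operatorname{ad}\mathcal P'(-1))$ has length $60\,\delta(A')$. Both sheaves have zero $p_*$, so
$$60\,\delta(A)=60\,\delta(A')+\operatorname{length}\mathcal Q.\tag{5.3}$$

We claim that $\delta(A')\ge\delta(A)$. If $r=2$, then $X_0$ is curvilinear. Its versal family is given by equations $x^a+\sum s_ix^i=0$, and each $s_0$ has order $1$ on the general line $L$. So $A$ is regular, hence it is the maximal order, and the claim follows.

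If $r\ge3$, Step 1 shows that $\mathbb P_5$ extends to $T$, where it is isomorphic to $\mathbb P(\mathcal E)$. Its restriction to $L$ is the bundle $\mathbb P_5$ of $\mathcal P'$. By Proposition 4.2, the lattices $A_0,A_0'$ of elements of trace zero therefore have the same projectivization, compatibly with the identification of their generic fibres. So $A_0'=t_1^aA_0$ for an integer $a$.

If $a<0$, then $A=\mathbb C[[t_1]]+t_1^{-a}A'$. Its special fibre is local with a square-zero maximal ideal of dimension $5$, which is not Gorenstein. Hence $a\ge0$ and $\delta(A')=\delta(A)+10a$. This proves the claim.

By (5.3) we get $\mathcal Q=0$. Thus $\mathcal F_L$ is locally free, and so is $\mathcal F$.

*Step 3. The bundle extends over $T$.*

Let $T_i$ be the subspace with coordinates $t_1,\dots,t_i$, and fix a point of the finite set $\Xi$. By Step 2, the adjoint bundle is free on the punctured spectrum of $T_2\times\mathbb P^1$ at that point. Lemma 5.1 with $z=t_i$ gives the same conclusion for $i=3,\dots,r$ in turn. So $\Xi=\emptyset$. $\square$

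*Proof of Theorems A and B i).* Let $\mathscr B^{lean}=\pi^{-1}(\mathscr C^{lean})$. The morphism $\pi\sigma$ is the identity on $\mathscr C^s$, hence on $\mathscr C^{lean}$ by Hartogs' principle.

The morphism $\sigma\pi$ and the identity define two icosahedral bundles over the smooth stack $\mathscr B^{lean}$. They are isomorphic over $\mathscr B^s$, whose complement has codimension at least $2$, so they are isomorphic. Therefore
$$\pi\colon\mathscr B^{lean}\longrightarrow\mathscr C^{lean}$$
is an isomorphism of stacks. Taking $Y$-points gives Theorem A. The isomorphisms of Proposition 4.1 extend in the same way. $\square$

**Remark 5.4.** The $G$-fat point cannot be included. If its versal family came from an icosahedral bundle, the smoothness of $\mathscr B$ would allow us to lift all its infinitesimal deformations. This contradicts [C–N, Theorem 3.5].

## 6. The equations of the cover

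We use the dictionary between equivariant and parahoric bundles of [B–S].

The type of $H_m$ is obtained by deleting a node of mark $m$ from the extended Dynkin diagram. Choose a conjugate $\lambda_m$ of the corresponding fundamental coweight such that $\Gamma_m$ acts by $\kappa_m^{-i}$ on its weight space $\mathfrak e^i$, $|i|\le m$. The Lie algebra of $H_m$ is then $\mathfrak e^{-m}\oplus\mathfrak e^0\oplus\mathfrak e^m$, and $\dim\mathfrak e^m=14,8,4$ for $m=2,3,5$.

Let $z$ be a coordinate at $p_m$ of character $\kappa_m$, and trivialize $\mathcal P$ equivariantly on the formal disc. Modify $\mathcal P$ by $\lambda_m(z)$, so that the new adjoint lattice is $\bigoplus z^i\mathfrak e^i[[z]]$. Then $\Gamma_m$ acts trivially on the new fibre.

The equivariant changes of trivialization have Lie algebra spanned by the $z^j\mathfrak e^i$ with $j\ge0$ and $j\equiv i \pmod m$. All of these preserve the lattice, except for $(i,j)=(m,0)$. So the modifications are parametrized by the quotient $F_m$ of $H_m$ by the parabolic subgroup with Lie algebra $\mathfrak e^{-m}\oplus\mathfrak e^0$.

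The weight $\lambda_m/m$ is minuscule for $H_m$. Its product with a root in the $\kappa_m$-eigenspace is $-1/m$ or $1-1/m$. Comparing with (3.2), we see that it is a weight of $U_m$. Hence $F_2$ is the quadric in $\mathbb P(U_2)$, while $F_3=\mathbb P(U_3)$ and $F_5=\mathbb P(U_5)$.

Modifying along the three orbits and descending, we obtain a morphism
$$h\colon Q\times_{\mathscr B}\mathbb P_3\times_{\mathscr B}\mathbb P_5\longrightarrow\operatorname{Bun}_{E_8}(\mathbb P^1/\Gamma).$$
Reversing the modifications identifies the source with the stack of $E_8$-bundles on $\mathbb P^1/\Gamma$ having a parabolic reduction of the appropriate type at each of the three branch points. So $h$ is smooth with irreducible fibres.

The non-trivial $E_8$-bundles on a line form an irreducible divisor $\Theta_0$. With its reduced structure it has degree $1$ on the Schubert line of the affine Grassmannian (see [Fa]).

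*Proof of Theorem B ii).* The root subgroup $\mathrm{SL}_2$ of the highest root in $\mathfrak e^m$ sweeps out a line in $F_m$. Conjugation by $\lambda_m(z)^{-1}$ turns this line into the Schubert line for the coordinate $z^m$. So $h^*\Theta_0$ has degree $(1,1,1)$ on the fibres over $\mathscr B$. Over $\mathscr C^{lean}$ it is therefore defined by a section $\theta$ of $\mathcal N_2^\vee\otimes\mathcal N_1\otimes\mathcal E$, twisted by a line bundle.

The divisor $h^*\Theta_0$ is irreducible and has positive degree on the fibres. It thus does not contain the whole fibre over either point of $\mathscr B^s$, and $\theta$ is nowhere zero on $\mathscr C^s$. The same holds for $\alpha$. Hence it suffices to show that $\theta$ and $\alpha$ are proportional at the open point.

There $\alpha$ is $\mathfrak S_6$-invariant, $\theta$ is semi-invariant, and the invariants form a line by (2.5). By (2.3), it remains to check that $\theta$ has degree $0$ at $A_*$.

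Let $\mathcal P_\tau=\mathcal P(\mu,\psi)$ be the corresponding bundle. The automorphism $\mu$ has weight $1$ on $\mathcal O(1)\subseteq\mathcal W_0$, so it acts at $p_m$ as $\mu_m^{-1}$. Choose maximal tori of the $H_m$ containing these cocharacters, and a triple of fixed points of the tori at which $\theta\ne0$. After conjugating by the Weyl groups we may take them to be the points defined by the $\lambda_m$. Then
$$(\mu_m,\lambda_m/m)=\varepsilon_m-1/m,$$
where $\varepsilon_m=1$ if the weight $\lambda_m/m$ occurs in $V^\uparrow$ and $\varepsilon_m=0$ otherwise. By Lemma 2.4 the degree of $\theta$ is $\varepsilon_2+\varepsilon_3+\varepsilon_5-1$.

The modified bundle is trivial and still carries the action of $\mu$. So each weight subbundle $\mathcal A_j$ of its adjoint bundle has degree $0$. Before the modification, $\sum j\deg\mathcal A_j=60(\mu,\mu)=120$. Each of the $60/m$ points in the orbit of $p_m$ adds $60(\mu_m,\lambda_m)$ to this sum. Therefore
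$$0=120+3600\Big(\varepsilon_2+\varepsilon_3+\varepsilon_5-\frac12-\frac13-\frac15\Big),$$
that is, $\varepsilon_2+\varepsilon_3+\varepsilon_5=1$. $\square$

## 7. Some consequences

The bundles $\mathcal P_2,\mathcal P_3,\mathcal P_5$ induce three members of one family of $E_8$-bundles on $Y$. So they have the same $E_8$-characteristic classes. We write down the first resulting relation. For a bundle of rank $r$ put $\Delta=2rc_2-(r-1)c_1^2$.

**Corollary 7.1.** *For every lean cover of a smooth variety $Y$, in the rational Chow ring of $Y$ we have*
$$\frac{\Delta(\mathcal N_2)}{32}=\frac{\Delta(\mathcal N_1)}9=\frac{\Delta(\mathcal E)+\Delta(\mathcal S)}5 .$$

*Proof.* The class $-\Delta/r$ is the sum of the squares of the Chern roots, normalized to have sum zero. The sums of the squares of the weights of $U_2$, $U_3$ and $U_5\oplus U_5'$ are $2$, $1$ and $1$ times the invariant form of $E_8$. Apply Theorem B i). $\square$

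For families of covers of $\mathbb P^1$, the proportionality of the first two classes was computed in [D–P].

**Corollary 7.2.** *Let $Y$ be a smooth projective curve. The Hurwitz stack of degree $6$ covers of $Y$ by smooth curves, with branch divisor of degree $b$, is an open substack of the stack of icosahedral bundles on the surface $Y\times\mathbb P^1$ with $c_2(\operatorname{ad}\mathcal P)=60b$.*

*Proof.* Such covers are lean, so Theorem A applies. By Grothendieck–Riemann–Roch, $c_2(\operatorname{ad}\mathcal P)=\deg\Theta$, which is $60b$ by Proposition 4.2. $\square$

**Remark 7.3.** Let $R$ be a $\mathbb C$-algebra. Any element of $E_8(R((z)))$ reglues the trivial bundle along a free orbit, and so defines an $R$-algebra of rank $6$. No equation has to be imposed on it. Conversely, by Theorem A and the uniformization theorem of [He], every lean cover arises in this way étale locally on the base.

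Our results concern complex schemes and lean covers, which leaves two questions open.

**Question 7.4.** Does Theorem A have a form over $\mathbb Z$, or over $\mathbb Z[1/30]$, continuing the parametrizations of [Bh] to rings of rank $6$?

**Question 7.5.** Can the covers with $G$-fat fibres be described by icosahedral bundles with prescribed singularities?
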